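# Quenched large deviations for random walk on the uniform infinite planar triangulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider simple random walk on the uniform infinite planar triangulation. We prove that, almost surely, the probability of going from $x$ to $y$ in $n$ steps is $\exp(-nI(d(x,y)/n)+o(n))$, where $d$ is the graph distance and $I$ is a deterministic convex function. The estimate is uniform over starting points within distance $n$ of the root and over speeds bounded away from $1$. In particular, the distance travelled by the walk satisfies a quenched large deviation principle. The main step is to show that the travel cost of the killed walk is asymptotically proportional to $d$, at all polynomial scales. We deduce a shape theorem for branching random walk.

## 1. Introduction

This paper establishes a quenched large deviation principle for simple random walk on the uniform infinite planar triangulation (UIPT). The existence of a quenched rate function is one of the basic questions about a random medium. It has been settled for random environments on $\mathbb Z^d$, for percolation clusters and for Galton–Watson trees. To our knowledge, it was open for every model of uniform random planar maps.

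A triangulation is a rooted planar map whose faces all have degree $3$. We allow loops and multiple edges. Let $\mathcal T_n$ be uniformly distributed over triangulations of the sphere with $n$ vertices. The UIPT $\mathcal T_\infty$ is the local limit of $\mathcal T_n$ [2, 18]. We write $\rho$ for the root vertex, $d$ for the graph distance, and $B_r$ for the set of vertices within distance $r$ of $\rho$. At each step, the simple random walk $(X_t)$ leaves its position along a uniformly chosen half-edge. Given the map, $P_x$ denotes its law when started from $x$, and $p_n(x,y)=P_x(X_n=y)$. The symbols $\mathbb P$ and $\mathbb E$ refer to the randomness of the map.

**Theorem 1.1.** *There is a deterministic, continuous and convex function $I:[0,1]\to[0,\infty)$, with $I(0)=0$ and $I(v)\ge v^2/2$, such that the following holds for almost every realization of $\mathcal T_\infty$.*

*(i) For every $\eta>0$,*
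$$\max_{x\in B_n,\ d(x,y)\le(1-\eta)n}\ \Big|\frac1n\log p_n(x,y)+I\Big(\frac{d(x,y)}n\Big)\Big|\ \longrightarrow\ 0 .$$

*(ii) Under $P_\rho$, the variables $d(\rho,X_n)/n$ satisfy a large deviation principle on $[0,1]$ with speed $n$ and rate function $I$.*

Let us describe the function $I$. Write $H_y$ for the hitting time of $y$ and set, for $\lambda>0$,
$$a_\lambda(x,y)=-\log E_x\big[e^{-\lambda H_y}\big].$$
This is the cost of reaching $y$ for a walk killed at rate $\lambda$.

**Theorem 1.2.** *For every $\lambda>0$ there is a constant $\alpha(\lambda)\in[\lambda,\infty)$ such that the following holds for all $\varepsilon,\delta,A>0$.*

*(i) For $n$ large, with probability at least $1-n^{-A}$, all vertices $x,y$ of $\mathcal T_n$ satisfy*
$$|a_\lambda(x,y)-\alpha(\lambda)d(x,y)|\le\varepsilon\, d(x,y)+n^\delta .\tag{1.1}$$

*(ii) Almost surely, for all large $n$, inequality (1.1) holds in $\mathcal T_\infty$ for all $x,y\in B_n$.*

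The rate function is then given by
$$I(v)=\sup_{\lambda>0}\big(v\,\alpha(\lambda)-\lambda\big).\tag{1.2}$$
The constant $\alpha(\lambda)$ comes from subadditivity, and we have no explicit formula for it.

The passage from Lyapunov exponents to quenched large deviations goes back to Sznitman [20] and Zerner [21], and we follow their method in Section 6. It was applied to percolation clusters by Kubota [13] and Mourrat [17]; see also [4], and [8] for Galton–Watson trees. On $\mathbb Z^d$, the analog of Theorem 1.2 comes from the subadditive ergodic theorem applied to translations. The UIPT has no translations. Moreover, a walk that moves at positive speed is expected to stay near geodesics, whose points are not typical points of the map.

The closest earlier work is that of Curien and Le Gall [7]. They proved that first-passage percolation distances on $\mathcal T_n$ and $\mathcal T_\infty$ are asymptotically proportional to $d$. Other families of maps are treated in [15, 19]. The results of [7] concern a single optimal path, and they hold in probability at the macroscopic scale. Here we sum over all paths, the cost of a step is unbounded and depends on the map, and we need estimates that hold almost surely and at mesoscopic scales. We use from [7] the layer decomposition, which is due to Krikun [12], the half-plane model, and one estimate on distances along its boundary.

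Let us outline the proof of Theorem 1.2. In the half-plane model, we define $\alpha(\lambda)$ as the asymptotic cost per layer of crossing a horizontal strip. Subadditivity shows that crossings are exponentially unlikely to be too costly. The difficulty is to rule out cheap crossings, from all starting points at once. To this end, we cut the strip along leftmost geodesics into independent slices, which a short path cannot traverse in large numbers. Coalescence of these geodesics reduces the problem to finitely many starting points, as in [7], and shows that cheap crossings are rare. An induction on scales then shows that their probability decays faster than any power. This bound is strong enough to absorb all the polynomial factors that arise when we pass to $\mathcal T_n$, move the root, and return to $\mathcal T_\infty$.

We conclude this introduction with a word on the typical behavior of the walk, which is much better understood. The UIPT is recurrent [9]. Subdiffusivity was first proved, for quadrangulations, in [3], and the displacement exponent of the UIPT is $1/4$ [10, 11]. Off-diagonal heat kernel bounds for the continuum model appear in [1]. These results do not identify an exponential rate at linear distances.

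Section 2 collects facts about layers and hulls. Section 3 studies slices in the half-plane model, and Section 4 contains the main estimate. Theorems 1.2 and 1.1 are proved in Sections 5 and 6 respectively. Section 7 gives applications and open questions.

**Table of notation.**

| Symbol | Meaning |
|---|---|
| $B_r^\bullet$ | hull of radius $r$ |
| $\mathcal L$, $\mathcal L_m$ | half-plane model, and its first $m$ layers |
| $\gamma_i$ | leftmost geodesic from the boundary vertex $i$ |
| $S_m(i,i')$ | slice of $\mathcal L_m$ between $\gamma_i$ and $\gamma_{i'}$ |
| $\deg^\uparrow$, $\deg^\downarrow$ | degree of a vertex in the layer above it, below it |
| $V_m$, $U_m$ | weight and cost of crossing $\mathcal L_m$ |
| $\kappa$ | $(1-e^{-\lambda})^{-1}$ |

## 2. Layers and hulls of random triangulations

A quantity depending on $r$ is called *negligible* if it is $O(r^{-A})$ for every $A$. Constants $c,C$ may change from line to line. By the strong Markov property, on any graph,
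$$a_\lambda(x,z)\le a_\lambda(x,y)+a_\lambda(y,z),\qquad a_\lambda(x,y)\le\lambda+\log\deg x\ \text{ if $x,y$ are neighbors}.\tag{2.1}$$

### 2.1. Enumeration

The following facts are in [7, Section 2.1 and Lemma 1]. Let $\mathbb T_{j,q}$ be the set of triangulations of the $q$-gon with $j$ inner vertices. Its elements have $3j+2q-3$ edges. Set $\sigma=12\sqrt3$. There are numbers $\mathsf C(q)\asymp q^{1/2}12^q$ such that, for $j,q\ge1$,
$$\#\mathbb T_{j,q}\le C\,\mathsf C(q)j^{-5/2}\sigma^j,\qquad\text{and}\qquad \#\mathbb T_{j,q}\ge c\,\mathsf C(q)j^{-5/2}\sigma^j\ \text{ if }j\ge q^2.\tag{2.2}$$
Furthermore, $Z(q)=\sum_j\sigma^{-j}\#\mathbb T_{j,q}\asymp q^{-5/2}12^q$. The Boltzmann distribution gives mass $\sigma^{-j}/Z(q)$ to each element of $\mathbb T_{j,q}$. By (2.2), a Boltzmann triangulation of the $q$-gon has at most $Cq^3$ edges on average.

Doubling the root edge and inserting a loop at $\rho$ between the two copies is a bijection from triangulations with $n$ vertices onto $\mathbb T_{n-1,1}$. It changes neither the vertex set nor the distances. Hulls are always taken after this transformation, whereas the walk always runs on the original map.

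### 2.2. Slots and layers

Let $\theta$ be the offspring distribution with generating function $1-(1+(1-s)^{-1/2})^{-2}$. It has mean $1$. By iteration, the associated Galton–Watson process started from one individual satisfies
$$\mathbb E\big[(1-u)^{Y_j}\big]=1-\frac{u}{(1+j\sqrt u)^2},\qquad \mathbb P(Y_j>0)=(j+1)^{-2}.\tag{2.3}$$

A *slot* is a pair $(\nu,M)$, where $\nu$ has law $\theta$ and, given $\nu$, the map $M$ is a Boltzmann triangulation of the $(\nu+2)$-gon. Let $|M|$ be its number of edges. Jensen's inequality gives
$$\mathbb E|M|^{1/3}\le C\,\mathbb E[\nu+2]<\infty.\tag{2.4}$$

A *layer* is built from slots $(\nu_i,M_i)_{i\in\mathbb Z}$ between an upper and a lower copy of the line $\mathbb Z$. Set $\pi(0)=0$ and $\pi(i+1)=\pi(i)+\nu_i$. Join each upper vertex $i$ to the lower vertices $\pi(i)$ and $\pi(i+1)$. This creates a triangle below each upper edge and a $(\nu_i+2)$-gon below each upper vertex $i$. We fill this polygon with $M_i$, gluing its two sides if $M_i$ is reduced to one edge. The $\nu_i$ lower edges of the polygon are the children of the upper edge $[i,i+1]$. The same construction, with indices taken cyclically, gives a layer between two cycles.

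### 2.3. The skeleton decomposition

Let $x$ be a vertex with $d(\rho,x)>r$. Take the union of the faces incident to a vertex of $B_{r-1}$, and add all components of its complement except the one containing $x$. The result is the hull $B_r^\bullet(\cdot,x)$. In $\mathcal T_\infty$, we leave out the infinite component instead. We use the following results from [7, Section 2], which are also stated in [16, Section 2].

A hull $\Delta$ of radius $r$ is a stack of $r$ layers between simple cycles $\partial_r,\dots,\partial_0$. Here $\partial_0$ is the root loop, and the vertices of $\partial_j$ are at distance $j$ from $\rho$. If $\partial_r$ has length $q$, then $\Delta$ is coded by a forest of $q$ trees decorated with slots. This forest has exactly one vertex at height $r$, which belongs to the first tree. Let $\mathbb Q_q$ be the law of $q$ independent Galton–Watson trees decorated with slots and stopped at height $r$. Writing $|\Delta|$ for the number of vertices, we have
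$$\mathbb P\big(B_r^\bullet(\mathcal T_\infty)=\Delta\big)=\frac{\mathsf C(q)}{\mathsf C(1)}\,\sigma^{1-|\Delta|}=\frac{12^{-q}\mathsf C(q)}{12^{-1}\mathsf C(1)}\,\mathbb Q_q(\Delta)\le C\sqrt q\ \mathbb Q_q(\Delta).\tag{2.5}$$
Since the last $q-1$ trees die out before height $r$, it follows from (2.3) that
$$\mathbb P\big(\partial_r\text{ has length }q\big)\le C\sqrt q\,\big(1-(r+1)^{-2}\big)^{q-1}.\tag{2.6}$$

**Lemma 2.1.** *We have $\mathbb P(|B_r^\bullet(\mathcal T_\infty)|>r^{15})\le Cr^{-2}$. In particular, almost surely for all large $r$, at most $r^{16}$ edges are incident to $B_r$.*

*Proof.* By (2.6), outside an event of negligible probability, the cycles $\partial_1,\dots,\partial_r$ have length at most $r^3$. There are then at most $r^4$ slots. By (2.5), given the forest, they are filled with Boltzmann triangulations, each of mean size at most $Cr^9$. We conclude with Markov's inequality and the Borel–Cantelli lemma. ∎

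The next lemma is a form of the absolute continuity relations of [7].

**Lemma 2.2.** *Let $o_n$ be a uniform vertex of $\mathcal T_n$. Let $\Delta$ be a hull of radius $r$ and perimeter $q$, and set*
$$P_n(\Delta)=\mathbb P\big(d(\rho,o_n)>r,\ B_r^\bullet(\mathcal T_n,o_n)=\Delta\big),\qquad P_\infty(\Delta)=\mathbb P\big(B_r^\bullet(\mathcal T_\infty)=\Delta\big).$$
*Then $P_n(\Delta)\le Cn^{3/2}P_\infty(\Delta)$. If $n-|\Delta|\ge q^2$, we also have $P_n(\Delta)\ge cP_\infty(\Delta)$.*

*Proof.* The pointed triangulations with hull $\Delta$ are obtained by gluing along $\partial_r$ a triangulation of the $q$-gon with $j=n-|\Delta|$ inner vertices, one of which is marked. Hence $P_n(\Delta)=j\,\#\mathbb T_{j,q}/(n\,\#\mathbb T_{n-1,1})$. Both bounds follow from (2.2) and (2.5). ∎

## 3. Slices in the half-plane

### 3.1. The half-plane model

We stack independent layers, numbered $1,2,\dots$ from the top, each built from independent slots. Layer $j$ lies between two copies of $\mathbb Z$, called levels $j-1$ and $j$. The resulting map $\mathcal L$ is the lower half-plane triangulation of [7, Section 3]. We write $\mathcal L_m$ for the union of its first $m$ layers. The construction gives the following property.

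**(S)** Let $y$ be a vertex of level $j$ that is a function of the first $j$ layers. Then the part of $\mathcal L$ below level $j$, seen from $y$, is distributed as $\mathcal L$ and is independent of these layers.

For a vertex $i$ of level $0$, let $\gamma_i$ be the downward path obtained by applying the maps $\pi$ of the successive layers. It is the leftmost geodesic from $i$. We write $\gamma_i(j)$ for its vertex at level $j$, and note that $\gamma_0(j)=0$.

For $i<i'$, the *slice* $S_m(i,i')$ is the part of $\mathcal L_m$ between $\gamma_i$ and $\gamma_{i'}$, and these two paths are its *sides*. It is built from the $i'-i$ decorated trees rooted at the edges of $[i,i']$. Thus $\gamma_{i'}(j)-\gamma_i(j)$ is a Galton–Watson process in $j$, and slices over intervals with disjoint interiors are independent.

We need one estimate on distances in $\mathcal L$, which is a special case of [7, Section 4, Proposition 15]. For every $A>0$, there is an integer $K$ such that, for all $m\ge1$,
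$$\mathbb P\big(\text{the vertices $0$ and $Km^2$ of level $0$ are at distance at least $Am$ in }\mathcal L\big)\ge\tfrac12 .\tag{3.1}$$

### 3.2. Traversing slices

The next lemma forces a path to traverse many independent maps with geodesic sides. This device appears in [14, Section 4] and in [7].

**Lemma 3.1.** *For every $\Lambda\ge1$, there is $c>0$ such that, for all integers $m,w\ge1$, the sides of $S_m(0,wm^2)$ are within distance $\Lambda m$ in this slice with probability at most $2e^{-cw}$.*

*Proof.* Choose $K$ as in (3.1) with $A=\Lambda+3$. If the sides of $S_m(0,Km^2)$ are within distance $\Lambda m$, then $0$ and $Km^2$ are within distance $(\Lambda+2)m$. This event therefore has probability at most $1/2$.

By planarity, a path joining the sides of $S_m(0,wm^2)$ contains, for each $0\le l<\lfloor w/K\rfloor$, a subpath that stays in $S_m(lKm^2,(l+1)Km^2)$ and joins its sides. These slices are independent, which gives the bound $2^{-\lfloor w/K\rfloor}$. ∎

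**Lemma 3.2.** *Let $\Lambda\ge1$. Let $m,w\ge1$ be integers, $x\ge2$ and $J\subset\{0,\dots,m\}$. The following holds outside an event of probability at most $C(e^{-cw}+\#J\,x^{-3/2})$, where $c,C$ depend only on $\Lambda$. Every path of $\mathcal L_m$ of length at most $\Lambda m$, started from a vertex $|y|\le m^2$ of level $0$, meets the levels of $J$ only at vertices $z$ with $|z|\le2xwm^2$.*

*Proof.* Set $N=(w+1)m^2$. By Lemma 3.1, outside an event of probability $4e^{-cw}$, no such path reaches $\gamma_N$ or $\gamma_{-N}$. By symmetry, it is enough to show that $Y=\gamma_N(j)$ satisfies $\mathbb P(Y\ge xN)\le8x^{-3/2}$ for $j\le m$.

Let $u=2/(xN)$ and $v=u/(1+j\sqrt u)^2$, so that $u-2ju^{3/2}\le v\le u$. By (2.3),
$$\mathbb E[(1-u)^Y]=(1-v)^N\le1-Nv+N^2v^2/2 .$$
The variable $(1-u)^Y-1+uY$ is nonnegative, and it is at least $1$ when $Y\ge xN$. Since $\mathbb EY=N$ and $j^2\le N$, we get
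$$\mathbb P(Y\ge xN)\le2Nju^{3/2}+N^2u^2/2\le8x^{-3/2}.\qquad∎$$

### 3.3. Degrees

For a vertex $y$ on a level, let $\deg^\uparrow y$ and $\deg^\downarrow y$ be its degrees in the layers just above and just below it. Each layer includes its two boundary lines, so that
$$\deg y\le\deg^\uparrow y+\deg^\downarrow y\le\deg^\uparrow y\,\deg^\downarrow y .$$
From now on until the end of Section 5, $\lambda>0$ is fixed. For $y$ on level $0$ and $j\ge1$, set
$$\xi_j(y)=\lambda+\log\deg^\downarrow\gamma_y(j-1)+\log\deg^\uparrow\gamma_y(j).$$
By (S), for fixed $y$, these variables are independent copies of $\xi=\xi_1(0)$.

**Lemma 3.3.** *We have $\mathbb E[e^{\xi/6}]<\infty$. Furthermore, in any given layer, the sum of $\deg^\uparrow z$ over the lower vertices $|z|\le m^3$ is at most $m^{10}$ with probability tending to $1$ as $m\to\infty$.*

*Proof.* The upper vertex $0$ has $\deg^\downarrow\le2+2|M_0|$. All edges of the layer at the lower vertex $0$ belong to the slots $i_-\le i\le i_+$, where $i_+$ is the first $i\ge0$ with $\nu_i>0$ and $i_-$ is the last $i<0$ with $\nu_i>0$. We use the inequality
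$$\Big(\sum_i|M_i|\Big)^{1/3}\le\sum_i|M_i|^{1/3}.$$
Together with (2.4) and Wald's identity, it shows that both degrees have a finite moment of order $1/3$. The first assertion follows from the Cauchy–Schwarz inequality.

By the law of large numbers, with probability tending to $1$, the slots meeting $[-m^3,m^3]$ have indices $|i|\le2m^3$, and $\sum_{|i|\le2m^3}|M_i|^{1/3}\le Cm^3$. The same inequality gives the second assertion. ∎

## 4. The main estimate

### 4.1. The cost of crossing a strip

Run the walk on the graph $\mathcal L_m$, and let $T$ be the first positive time at which it is on level $0$ or level $m$. For $y$ on level $0$ and $z$ on level $m$, set
$$V_m(y,z)=E_y\big[e^{-\lambda T};X_T=z\big],\qquad V_m(y)=\sum_zV_m(y,z),\qquad U_m(y)=-\log\max_z\frac{V_m(y,z)}{\deg^\uparrow z}.$$
The same definitions apply to a stack of $m$ cyclic layers. We use the word *strip* in both cases.

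Suppose that a graph $G$ is obtained from a strip by attaching something above its upper level and something below its lower level. For the walk on $G$, the paths counted in $V_m(y,z)$ have total weight
$$\frac{\deg^\downarrow y}{\deg y}\,V_m(y,z),\tag{4.1}$$
since only the probability of the first step is modified. Recall that $\kappa=(1-e^{-\lambda})^{-1}$.

**Lemma 4.1.** *Start the walk on $G$ from any vertex of the upper level, and let $\tau$ be the hitting time of the lower level. For every subset $W$ of the upper level,*
$$E\big[e^{-\lambda\tau};\ \text{the last visit to the upper level before $\tau$ is in }W\big]\le\kappa\sup_{y\in W}V_m(y).$$

*Proof.* Decompose according to the time $t$ and the position $y$ of this last visit. The rest of the path is one of those counted in $V_m(y)$. Use (4.1) and $\sum_{t\ge0}e^{-\lambda t}=\kappa$. ∎

We define
$$\alpha=\alpha(\lambda)=\inf_{m\ge1}\frac{\mathbb E\,U_m(0)}m .$$
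Since $U_m(0)\ge\lambda m$ and $U_1(0)\le\xi$, there is a constant $c_0$, independent of $\lambda$, such that
$$\lambda\le\alpha(\lambda)\le\mathbb E\xi=\lambda+c_0.\tag{4.2}$$

**Lemma 4.2.** *The variables $U_m(0)/m$ converge to $\alpha$ in $L^1$. For every $\varepsilon>0$, the probability that $U_m(0)>(\alpha+\varepsilon)m$ decays exponentially in $m$.*

*Proof.* Let $z$ be the leftmost maximizer in the definition of $U_m(0)$. Concatenate paths at $z$ and apply (4.1), noting that $\deg^\downarrow z/\deg z\ge1/\deg^\uparrow z$. This gives
$$U_{m+l}(0)\le U_m(0)+U'_l(z),$$
where $U'$ refers to the layers below level $m$. By (S), $U'_l(z)$ is distributed as $U_l(0)$ and is independent of the first $m$ layers.

Hence $U_m(0)$ is bounded by a sum of independent variables, namely $\lfloor m/l\rfloor$ copies of $U_l(0)$ and fewer than $l$ copies of $U_1(0)$. The case $l=1$ and Lemma 3.3 show that each $U_l(0)$ has an exponential moment. Choose $l$ such that $\mathbb EU_l(0)/l$ is close to $\alpha$. Cramér's bound gives the second assertion, and the law of large numbers gives $\mathbb E(U_m(0)/m-\alpha)_+\to0$. Since $\mathbb EU_m(0)\ge\alpha m$, the convergence in $L^1$ follows. ∎

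### 4.2. Cheap crossings

Fix $\Lambda\ge1$ such that $\lambda\Lambda\ge\alpha+2$. Paths longer than $\Lambda m$ contribute at most $e^{-\lambda\Lambda m}$ to $V_m(y)$. For $\beta>0$, set
$$f(m,\beta)=\mathbb P\big(\kappa V_m(y)>e^{-\beta m}\text{ for some }|y|\le m^2\big).$$

**Lemma 4.3.** *If $0<\beta<\alpha$, then $f(m,\beta)\to0$ as $m\to\infty$.*

*Proof.* Choose $\eta\in(0,1/2)$ such that $\beta+2(\mathbb E\xi+1)\eta<\alpha$, and set $h=\lfloor\eta m\rfloor$. Let $\mathcal E_m$ be the event that some $|y|\le m^2$ satisfies both $\gamma_y(h)=\gamma_0(h)$ and $\kappa V_m(y)>e^{-\beta m}$. We first prove that $\mathbb P(\mathcal E_m)\to0$. In this proof, we discard events whose probability tends to $0$.

Apply Lemma 3.2 with $w=\lfloor\sqrt m\rfloor$, $x=\sqrt m/2$ and $J=\{m\}$, and apply Lemma 3.3 to layer $m$. We obtain, for all $|y|\le m^2$,
$$V_m(y)\le e^{-\lambda\Lambda m}+m^{10}e^{-U_m(y)}.$$
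On $\mathcal E_m$, the vertex $y$ therefore satisfies $U_m(y)\le\beta m+O(\log m)$.

Add an independent layer, numbered $0$, between levels $-1$ and $0$. Let $U^*$ be the variable $U_{m+1}(0)$ for the enlarged strip. Consider the path that starts from the vertex $0$ of level $-1$, follows $\gamma_0$ down to level $h$, and follows $\gamma_y$ up to $y$. We may continue it with any path counted in $V_m(y,z)$. By (4.1),
$$U^*\le U_m(y)+\log\deg^\uparrow y+\sum_{j=0}^{h+1}\xi_j(0)+\sum_{j=1}^{h+1}\xi_j(y).$$
By Lemma 3.3, $\log\deg^\uparrow y\le10\log m$. By Cramér's bound and a union bound over $|y|\le m^2$, each of the two sums is at most $(\mathbb E\xi+1)(h+2)$. On $\mathcal E_m$, we thus have
$$U^*\le\big(\beta+2(\mathbb E\xi+1)\eta\big)m+O(\log m).$$
Since $U^*/m\to\alpha$ in probability, we get $\mathbb P(\mathcal E_m)\to0$.

Now fix $s\in(0,1)$, and set $\ell=\lceil sm^2\rceil$ and $y_i=i\ell$ for $|i|\le\lceil1/s\rceil$. Suppose that at most one of the $\ell$ trees rooted in $[y_i,y_{i+1}]$ reaches generation $h$. Then every $y$ in this interval has $\gamma_y(h)=\gamma_{y_i}(h)$ or $\gamma_y(h)=\gamma_{y_{i+1}}(h)$. By (2.3), this assumption fails with probability at most $\ell^2(h+1)^{-4}$. Applying the first part of the proof around each $y_i$, we get
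$$\limsup_{m\to\infty}f(m,\beta)\le2\lceil1/s\rceil\,s^2\eta^{-4}.$$
Let $s\to0$ to conclude. ∎

The next proposition improves this qualitative bound by an induction on scales, of a kind that is standard in percolation theory.

**Proposition 4.4.** *Let $0<\beta<\alpha$. There is an increasing sequence of integers $(m_k)$, with $\log m_{k+1}/\log m_k\to1$, along which $f(m,\beta)$ is negligible.*

*Proof.* Fix $\beta_0\in(\beta,\alpha)$. Set $N_k=(k+k_0)^2$, where $k_0\ge3$ is so large that $\beta_0\prod_{k\ge0}(1-7/N_k)\ge\beta$. Define
$$\beta_{k+1}=(1-7/N_k)\beta_k,\qquad m_{k+1}=N_km_k,\qquad\varphi_{k+1}=\varphi_k^{1.1}.$$
We take $\varphi_0>0$ small, and in particular such that $N_k\le\varphi_k^{-0.01}$ for all $k$. By Lemma 4.3, we can then choose $m_0$ such that $f(m_0,\beta_0)\le\varphi_0$ and $\beta m_0\ge\log(2\kappa)$.

We prove by induction that $f(m_k,\beta_k)\le\varphi_k$. This is enough, because $k\le\log m_k=O(k\log k)$ for large $k$, whereas $\log(1/\varphi_k)$ grows geometrically.

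Assume the bound at rank $k$, and write $m,N,\varphi$ for $m_k,N_k,\varphi_k$. Apply Lemma 3.2 to the strip $\mathcal L_{Nm}$, with
$$w=\lceil\varphi^{-0.01}\rceil,\qquad x=\varphi^{-0.8},\qquad J=\{0,m,\dots,(N-1)m\}.$$
Let $W=[-2xwN^2m^2,\,2xwN^2m^2]$. Outside an event of probability $C\varphi^{1.19}$, paths of length at most $\Lambda Nm$ started from $|y|\le(Nm)^2$ meet the levels of $J$ only in $W$.

Cut $\mathcal L_{Nm}$ into $N$ strips of height $m$. They are independent copies of $\mathcal L_m$. Call one of them *bad* if $\kappa V_m(z)>e^{-\beta_km}$ for some vertex $z\in W$ of its upper level. Covering $W$ by translates of $[-m^2,m^2]$, we see that a strip is bad with probability at most
$$(2xwN^2+1)\varphi\le5\varphi^{0.17}.$$
The probability of having seven or more bad strips is therefore at most $(5N\varphi^{0.17})^7\le5^7\varphi^{1.12}$.

Suppose that neither exceptional event occurs. Apply the strong Markov property at the hitting times of the levels $m,2m,\dots,Nm$, and use Lemma 4.1 in each strip that is not bad. For $|y|\le(Nm)^2$, we get
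$$\kappa V_{Nm}(y)\le\kappa\big(e^{-\lambda\Lambda Nm}+e^{-\beta_km(N-6)}\big)\le e^{-\beta_km(N-7)}=e^{-\beta_{k+1}m_{k+1}}.$$
Hence $f(m_{k+1},\beta_{k+1})\le C\varphi^{1.19}+5^7\varphi^{1.12}$. The constant $C$ depends only on $\Lambda$, so this is at most $\varphi^{1.1}$ if $\varphi_0$ was chosen small enough. ∎

### 4.3. Regular slices

Fix $0<\varepsilon<\min(1,\alpha)$, and let $(m_k)$ be given by Proposition 4.4 with $\beta=\alpha-\varepsilon/2$. Define $\overline V_m$ like $V_m$, but keeping only paths of length at most $\Lambda m$. We say that the slice $S_m(-m^3,m^3)$ is *regular* if:

- (a) the vertex $0$ of level $0$ is at distance more than $\Lambda m$ from both sides;
- (b) $\kappa\big(\overline V_m(0)+e^{-\lambda\Lambda m}\big)\le e^{-(\alpha-\varepsilon)m}$;
- (c) $\overline V_m(0,z)\ge e^{-(\alpha+\varepsilon)m}$ for some $z$.

Under (a), the quantities in (b) and (c) can be computed from the slice alone. They are thus unchanged if the slice is placed inside another strip.

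**Corollary 4.5.** *Along the sequence $(m_k)$, the probability that $S_m(-m^3,m^3)$ is not regular is negligible.*

*Proof.* Use Lemma 3.1 with $w=m$ for (a), and Proposition 4.4 for (b). For (c), use Lemma 4.2 with $\varepsilon/2$ and the bound $\max_z\overline V_m(0,z)\ge e^{-U_m(0)}-e^{-\lambda\Lambda m}$. ∎

## 5. Asymptotics of the travel cost

In this section we prove Theorem 1.2. We keep $\varepsilon$ and $(m_k)$ as in Section 4.3.

Let $r$ be large, and let $m$ be the largest term of $(m_k)$ with $m\le r^{1/10}$. Then $m\ge r^{1/11}$. In a hull of radius $r$, consider the strips between $\partial_{r-(i-1)m}$ and $\partial_{r-im}$, for $1\le i\le(r-2)/m$. Their vertices are at distance at least $2$ from $\rho$, so they are not affected by the transformation of the root edge.

A strip is *thin* if its upper cycle has at most $2m^3$ edges, and *thick* otherwise. For each vertex $y$ on the upper cycle of a thick strip, the $m^3$ trees on either side of $y$ form a slice of height $m$. We call the hull *good* if all these slices are regular and there are at most $2m^3$ thin strips. In a good hull, the total height of the thick strips is at least $r-2m^4-m-2\ge r-\sqrt r$.

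**Lemma 5.1.** *The probability that $B_r^\bullet(\mathcal T_\infty)$ is not good is negligible.*

*Proof.* By (2.5) and (2.6), it is enough to bound, uniformly in $q\le r^3$, the $\mathbb Q_q$-probability of the corresponding event for the forest.

Under $\mathbb Q_q$, each generation has mean size $q$. Given the earlier generations, each of the slices under consideration is distributed as $S_m(-m^3,m^3)$. The expected number of irregular slices is thus at most $rq$ times the probability in Corollary 4.5. This is negligible.

By (2.3), a population of size at most $2m^3$ dies out within $2m^2$ generations with probability at least $1/2$. By the strong Markov property, the probability that more than $2m^3$ generations have size in $[1,2m^3]$ is at most $2^{-m}$. ∎

**Lemma 5.2.** *Let $x$ be a vertex of a triangulation with $n$ vertices, such that $d(\rho,x)=r+1$ and $B_r^\bullet(\cdot,x)$ is good. Then*
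$$(\alpha-\varepsilon)(r-\sqrt r)\le a_\lambda(x,\rho)\le(\alpha+\varepsilon)r+2r^{10/11}\big(\lambda+\log(6n)\big).$$

*Proof.* To go from $x$ to $\rho$, the walk must hit the cycles $\partial_r,\partial_{r-1},\dots$ in this order. By Lemma 4.1 and property (b), each thick strip contributes a factor at most $e^{-(\alpha-\varepsilon)m}$ to $E_x[e^{-\lambda H_\rho}]$. This gives the lower bound.

For the upper bound, note that all degrees are at most $6n$. Let $y$ be on the upper cycle of a thick strip. By (4.1) and property (c), some vertex $z$ of the lower cycle satisfies
$$a_\lambda(y,z)\le(\alpha+\varepsilon)m+\log(6n).$$
Start from $x$ and step to a neighbor on $\partial_r$. Cross each thick strip as just described, and cross each of the other layers by a single downward edge. There are at most $r^{10/11}$ thick strips and at most $\sqrt r+1$ single edges. We conclude with (2.1). ∎

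*Proof of Theorem 1.2.* (i) We first take $y=\rho$. Consider the event that some vertex $x$ of $\mathcal T_n$, at distance $r+1\ge n^{\delta/2}$ from $\rho$, has a hull $B_r^\bullet(\mathcal T_n,x)$ that is not good. By Lemma 2.2, its probability is at most
$$Cn^{5/2}\sum_{r\ge n^{\delta/2}-1}\mathbb P\big(B_r^\bullet(\mathcal T_\infty)\text{ is not good}\big),$$
which is negligible by Lemma 5.1.

Outside this event, Lemma 5.2 gives $|a_\lambda(x,\rho)-\alpha d(x,\rho)|\le2\varepsilon d(x,\rho)$ whenever $d(x,\rho)\ge n^{\delta/2}$ and $n$ is large. For the other vertices, (2.1) shows that $a_\lambda(x,\rho)$ and $\alpha d(x,\rho)$ are both at most $n^\delta$. Since $\varepsilon$ is arbitrary, (1.1) holds for $y=\rho$ and all $x$, outside an event of negligible probability.

The law of $\mathcal T_n$ is invariant under re-rooting at a uniform oriented edge, and there are fewer than $6n$ oriented edges. Allowing all vertices $y$ thus multiplies the probability of failure by at most $6n$.

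(ii) We may assume $\delta<1$. For $x,y\in B_r$, set
$$\bar a(x,y)=-\log E_x[e^{-\lambda H_y};H_y\le r^2].$$
Then $0\le e^{-a_\lambda}-e^{-\bar a}\le e^{-\lambda r^2}$. Hence $|a_\lambda-\bar a|\le1$ for large $r$, as soon as one of the two quantities is $O(r)$.

Set $R=r^3$. Call a hull of radius $R$ *faulty* if
$$|\bar a(x,y)-\alpha d(x,y)|>\varepsilon d(x,y)+r^\delta+1\quad\text{for some }x,y\in B_r .$$
This is indeed a property of the hull. Take $n=R^{31}=r^{93}$. If $\mathcal T_n$ satisfies (1.1) with exponent $\delta/93$, none of its hulls of radius $R$ is faulty.

The lower bound of Lemma 2.2 applies to all hulls with at most $R^{15}$ vertices. By Lemma 2.1 and part (i), the probability that $B_R^\bullet(\mathcal T_\infty)$ is faulty is therefore $O(R^{-2})$. By the Borel–Cantelli lemma, almost surely for large $r$,
$$|a_\lambda(x,y)-\alpha d(x,y)|\le\varepsilon d(x,y)+r^\delta+2\quad\text{for all }x,y\in B_r .$$
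Since $\delta$ is arbitrary, this proves (ii). ∎

**Remark 5.3.** The function $\lambda\mapsto a_\lambda(x,y)$ is nondecreasing and concave. By Theorem 1.2(ii), so is $\alpha$, which is therefore continuous on $(0,\infty)$. By monotonicity in $\lambda$, assertion (ii) then holds almost surely for all $\lambda,\varepsilon,\delta>0$ simultaneously.

## 6. Proof of the main result

Define $I$ by (1.2). By (4.2), we have $I(0)=0$ and $0\le I\le c_0$ on $[0,1]$. As a supremum of increasing affine functions, $I$ is convex, nondecreasing and lower semicontinuous. Being finite, it is continuous on $[0,1]$.

The following proposition is deterministic. Its proof is the tilting argument of [20, 21].

**Proposition 6.1.** *Let $t_n\to\infty$ be integers. Let $x_n,y_n$ be vertices of a triangulation $G_n$, with $d(x_n,y_n)\le t_n$ and $d(x_n,y_n)/t_n\to v$. Let $D_n$ be the ball of radius $2t_n$ around $x_n$. Assume that $e^{o(t_n)}$ edges are incident to $D_n$ and that, for every $\lambda>0$,*
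$$\max_{x,y\in D_n}|a_\lambda(x,y)-\alpha(\lambda)d(x,y)|=o(t_n).$$
*Then $\limsup t_n^{-1}\log p_{t_n}(x_n,y_n)\le-I(v)$. If $v<1$, the limit exists and equals $-I(v)$.*

*Proof.* We drop the index $n$ and write $d=d(x,y)$. For every $\lambda>0$,
$$p_t(x,y)\le P_x(H_y\le t)\le e^{\lambda t-a_\lambda(x,y)}.$$
This gives the upper bound. From now on, assume $v<1$.

*Step 1: waiting at $y$.* By reversibility and the Cauchy–Schwarz inequality, for $2s\le t$,
$$p_{2s}(y,y)\ge\Big(\#D_n\cdot\max_{D_n}\deg\Big)^{-1}=e^{-o(t)}.$$
Going around a face incident to $y$ gives $p_3(y,y)\ge e^{-o(t)}$. Hence $p_s(y,y)\ge e^{-o(t)}$ uniformly for $3\le s\le t$. It is therefore enough to prove that
$$\liminf t^{-1}\log P_x(H_y\le t-3)\ge-I(v).\tag{6.1}$$
If $v=0$, this follows from $P_x(H_y\le t-3)\ge e^{-a_1(x,y)}-e^{-(t-3)}$. We now assume $v>0$.

*Step 2: tilting.* Suppose that $\alpha$ is differentiable at $\lambda$, and set $u=\alpha'(\lambda)$. Let $x',y'\in D_n$ be at a distance $d'$ with $\liminf d'/t>0$. Let $\widetilde P$ be the law $P_{x'}$ weighted by $e^{-\lambda H_{y'}}$ and normalized. For $|s|<\lambda$,
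$$\log\widetilde E\big[e^{sH_{y'}}\big]=d'\big(\alpha(\lambda)-\alpha(\lambda-s)\big)+o(d').$$
Chebyshev's exponential inequality with small $s$ of either sign shows that $H_{y'}/d'\to u$ in $\widetilde P$-probability. Undoing the weighting, we get for every $\varepsilon>0$
$$P_{x'}\big(H_{y'}\le(u+\varepsilon)d'\big)\ge\exp\big(-d'(\alpha(\lambda)-\lambda u)-o(d')\big).\tag{6.2}$$

*Step 3: combining two speeds.* Fix $u_0\in(1,1/v)$ and $\varepsilon>0$ such that $u_0+\varepsilon<1/v$. Set
$$\Phi=\sup_{\lambda>0}\big(\alpha(\lambda)-\lambda u_0\big)=u_0I(1/u_0).$$
We claim that there are differentiability points $\lambda_1,\lambda_2$ of $\alpha$, with slopes $u_1,u_2$, and weights $w_1,w_2\ge0$ with sum $1$, such that
$$\sum_iw_iu_i\le u_0,\qquad\sum_iw_i\big(\alpha(\lambda_i)-\lambda_iu_i\big)\le\Phi+\varepsilon .\tag{6.3}$$

By (4.2), the concave function $\alpha(\lambda)-\lambda u_0$ tends to $-\infty$ as $\lambda\to\infty$. Suppose first that it has a maximizer $\lambda_*>0$. Take $\lambda_1<\lambda_*<\lambda_2$ close to $\lambda_*$. Then $u_1\ge u_0\ge u_2$, and we choose the weights so that $\sum_iw_iu_i=u_0$. The second sum in (6.3) tends to $\Phi$ as $\lambda_1,\lambda_2\to\lambda_*$. If there is no maximizer, the function is decreasing, so $\alpha'\le u_0$ and $\Phi=\alpha(0+)$. In that case we take $\lambda_1=\lambda_2$ small. This proves the claim.

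Let $z$ be the vertex at distance $\lfloor w_1d\rfloor$ from $x$ on a geodesic from $x$ to $y$. Apply (6.2) from $x$ to $z$ with $\lambda_1$, and from $z$ to $y$ with $\lambda_2$, omitting a piece whose weight is zero. The total time is at most $(u_0+\varepsilon)d+O(1)\le t-3$. By the strong Markov property, the left side of (6.1) is at least $-v(\Phi+\varepsilon)$. Let $\varepsilon\to0$ and then $u_0\uparrow1/v$. Since $I$ is continuous, we obtain (6.1). ∎

*Proof of Theorem 1.1.* Fix a realization of $\mathcal T_\infty$ for which the conclusions of Lemma 2.1 and Remark 5.3 hold. Proposition 6.1 applies with $t_n=n$ to any $x_n\in B_n$ and $y_n$ such that $d(x_n,y_n)/n$ converges in $[0,1]$. Arguing along subsequences and using the continuity of $I$, we get (i). In the same way we get, uniformly in $y\in B_n$,
$$p_n(\rho,y)\le\exp\big(-nI(d(\rho,y)/n)+o(n)\big).\tag{6.4}$$

Since $\#B_n$ grows at most polynomially, (6.4) gives the large deviation upper bound. For the lower bound, apply (i) to a vertex at distance $\lfloor vn\rfloor$ from $\rho$, for $v<1$, and use the continuity of $I$ at $1$.

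Finally, the Carne–Varopoulos bound [5] states that
$$p_n(x,y)\le2\sqrt{\deg y/\deg x}\ e^{-d(x,y)^2/2n}.$$
Together with (i), it gives $I(v)\ge v^2/2$. ∎

## 7. Applications and problems

### 7.1. Branching random walk

Start with one particle at $\rho$ in $\mathcal T_\infty$. At each time, every particle is replaced by an independent random number of children, and each child makes an independent step of simple random walk. We assume that the number of children has a fixed law, supported on $\{1,\dots,K\}$, with mean $b>1$. Let $N_n(y)$ be the number of particles at $y$ at time $n$, and set
$$v_*=\sup\{v\in[0,1]:I(v)<\log b\}>0 .$$
The following result is an analog of the shape theorem of Comets and Popov [6] on $\mathbb Z^d$.

**Theorem 7.1.** *Almost surely, for every $\varepsilon>0$ and all large $n$, the set of vertices occupied at time $n$ contains $B_{(v_*-\varepsilon)n}$ and is contained in $B_{(v_*+\varepsilon)n}$. Moreover, uniformly in $y\in B_{(v_*-\varepsilon)n}$,*
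$$\frac1n\log N_n(y)=\log b-I\Big(\frac{d(\rho,y)}n\Big)+o(1).$$

*Proof.* Fix a typical realization of the map. The mean of $N_n(y)$ is $b^np_n(\rho,y)$. The function $I$ is strictly increasing, because it is convex and vanishes only at $0$. The outer inclusion and the upper bound on $N_n(y)$ thus follow from (6.4), Markov's inequality and the Borel–Cantelli lemma.

For the lower bound, fix a small $\eta>0$ and set $t=\lfloor\eta n\rfloor$. Almost surely for large $n$, there are at least $b^{t/2}$ particles at time $t$. By Lemma 2.1, some vertex $x_0\in B_t$ then carries at least $b^{t/3}$ of them. We argue conditionally on the process up to time $t$.

Let $y\in B_{(v_*-\varepsilon)n}$ and $v'=d(x_0,y)/(n-t)$. If $\eta$ is small, then $v'\le v_*-\varepsilon/2$. Set $\ell=\lfloor\sqrt n\rfloor$, and split the remaining time $n-t$ into blocks of lengths $\ell_i\in[\ell,2\ell]$. Let $x_i$ be the vertex at distance $\lfloor v'(\ell_1+\dots+\ell_i)\rfloor$ from $x_0$ on a fixed geodesic to $y$. By Theorem 1.2(ii) with $\delta=1/4$, Proposition 6.1 applies at the time scale $\ell$. Uniformly in $i$, $x_0$ and $y$, it gives
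$$\mu_i:=b^{\ell_i}p_{\ell_i}(x_{i-1},x_i)=\exp\big(\ell_i(\log b-I(v')+o(1))\big)\ge2 .$$

Suppose that $N\ge b^{t/3}$ particles are at $x_{i-1}$ at the start of block $i$. The number of their descendants at $x_i$ at the end of the block is a sum of $N$ independent variables, with mean $\mu_i$ and bounded by $K^{2\ell}$. By Chebyshev's inequality, this sum is at least $N\mu_i/2\ge N$, except with probability $K^{4\ell}b^{-t/3}$. This bound is exponentially small in $n$, so it can be summed over $i$, $y$ and $n$. Almost surely for large $n$, we get
$$N_n(y)\ge\prod_i(\mu_i/2)=\exp\big((n-t)(\log b-I(v'))-o(n)\big)$$
for all such $y$. Since $v'=d(\rho,y)/n+O(\eta)$ and $\eta$ is arbitrary, the proof is complete. ∎

### 7.2. Finite triangulations and the Brownian map

By (2.1), the function $a_\lambda^{\rm s}(x,y)=\frac12\big(a_\lambda(x,y)+a_\lambda(y,x)\big)$ is a distance on the vertex set of $\mathcal T_n$.

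**Corollary 7.2.** *(i) For every $\lambda>0$, the vertex set of $\mathcal T_n$, equipped with $3^{1/4}\alpha(\lambda)^{-1}n^{-1/4}a_\lambda^{\rm s}$, converges in distribution to the Brownian map for the Gromov–Hausdorff topology.*

*(ii) Let $\delta,\eta>0$, and let $t_n\ge n^\delta$ be integers. Then, in probability,*
$$\max_{x,y\in\mathcal T_n:\ d(x,y)\le(1-\eta)t_n}\ \Big|\frac1{t_n}\log p_{t_n}(x,y)+I\Big(\frac{d(x,y)}{t_n}\Big)\Big|\ \longrightarrow\ 0 .$$

*Proof.* Le Gall [14, Theorem 1.1] proved the convergence in (i) for the distance $3^{1/4}n^{-1/4}d$. In particular, the diameter of $\mathcal T_n$ divided by $n^{1/4}$ is tight. Theorem 1.2(i) then shows that $n^{-1/4}\max|a_\lambda^{\rm s}-\alpha(\lambda)d|\to0$ in probability, which proves (i).

For (ii), realize all the maps $\mathcal T_n$ on one probability space. By Theorem 1.2(i) with exponent $\delta/2$, the Borel–Cantelli lemma and monotonicity in $\lambda$, the assumptions of Proposition 6.1 hold almost surely for all choices of $x_n$. We conclude as in the proof of Theorem 1.1(i). ∎

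### 7.3. Questions

Our method does not give the behavior of $I$ near $0$. The displacement exponent $1/4$ suggests that $I(v)=v^{4/3+o(1)}$, so that the bound $I(v)\ge v^2/2$ should not be sharp. We also do not know whether $\alpha$ is differentiable, or whether Theorem 1.1(i) remains true with $\eta=0$.

Finally, one may ask for an annealed large deviation principle. Under the annealed law, the map can help the walk by forming a long thin tube. It would be interesting to determine the speeds at which the annealed rate is strictly smaller than $I$.
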